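\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\law}{\stackrel{\mathrm{law}}{=}}

\begin{document}
\title{Exact diffusivities and Gaussian fluctuations in periodic KPZ}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The endpoint and the free energy of the continuum directed polymer on a cylinder obey central limit theorems. Their variances were previously known as expectations of functionals of several Brownian bridges. We evaluate both as elementary one-dimensional integrals. This proves the replica predictions of Brunet and Derrida and of Brunet, including Brunet's differential relation between the two constants. More generally, we compute the covariance of the free energies at any two slopes, and obtain the joint Gaussian limit of all quenched cumulants of the endpoint. We also show that both central limit theorems hold, with sharp constants, on a torus of length $L\to\infty$ throughout the regime $t\gg L^{3/2}$.
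\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $\xi$ be a spacetime white noise on $\R\times\bT$, where $\bT=\R/\Z$, extended periodically to $\R\times\R$. For $\beta>0$, consider the stochastic heat equation in the It\^o sense,
\begin{equation}\label{e.she}
\partial_tZ=\tfrac12\Delta Z+\beta Z\xi,\qquad Z(0,x)=\delta(x),\qquad x\in\R.
\end{equation}
The partition function, the quenched endpoint density and the quenched mean of the associated directed polymer are
\[
\bar Z_t=\int_\R Z(t,x)dx,\qquad \rho(t,x)=\frac{Z(t,x)}{\bar Z_t},\qquad X_t=\int_\R x\rho(t,x)dx .
\]
The endpoint differs by at most one from the winding number of the path around the cylinder. By \cite{GK21,BGK21,DGK23},
\[
\frac{\log\bar Z_t+\gamma t}{\sqrt t}\Rightarrow\cN(0,\Sigma^2(\beta))\quad\text{as }t\to\infty,\qquad \gamma=\frac{\beta^2}2+\frac{\beta^4}{24}.
\]
By \cite{GK22}, the annealed endpoint law $\EE\rho(t,x)dx$, rescaled by $\sqrt t$, converges to $\cN(0,\sigma^2(\beta))$. The main theorem of Gu and Komorowski \cite{GK23} represents $\sigma^2(\beta)$ by a nested expectation over three independent Brownian bridges. A representation of the same type for $\Sigma^2(\beta)$ was found in \cite{DGK23}. Our first result evaluates both constants.

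\begin{theorem}\label{t.main}
For every $\beta>0$,
\begin{align}
\sigma^2(\beta)&=\beta\int_0^\infty u^2(2-u^2)e^{-u^2}\coth\frac{\beta u}2\,du,\label{e.sigma}\\
\Sigma^2(\beta)&=\beta^3\int_0^\infty u^2e^{-u^2}\coth\frac{\beta u}2\,du.\label{e.Sigma}
\end{align}
The two constants are related by
\begin{equation}\label{e.brunet}
\sigma^2(\beta)=-\frac{\beta^3}2\frac{d}{d\beta}\Big(\frac{\Sigma^2(\beta)}{\beta^4}\Big).
\end{equation}
As $\beta\to\infty$,
\begin{equation}\label{e.large}
\sigma^2(\beta)=\frac{\sqrt\pi}8\beta+\frac{8\zeta(3)}{\beta^2}+O(\beta^{-4}),\qquad
\Sigma^2(\beta)=\frac{\sqrt\pi}4\beta^3+4\zeta(3)+O(\beta^{-2}).
\end{equation}
\end{theorem}

Both constants come from a single function. Define the centered free energy at slope $\theta\in\R$ by
\[
F_t(\theta)=\log\int_\R e^{\theta x}Z(t,x)dx-\tfrac12\theta^2t+\gamma t,
\]
and let
\begin{equation}\label{e.R}
\begin{aligned}
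R(\theta)&=\frac12\int_0^\infty s(s+|\theta|)\Big(\coth\frac s2+\coth\frac{s+|\theta|}2\Big)e^{-s(s+|\theta|)/\beta^2}ds\\
&=\sum_{k\in2\pi\Z}\int_0^\infty\frac{w\,e^{-w/\beta^2}}{w+k^2-ik\theta}\,dw.
\end{aligned}
\end{equation}
The equality of the two expressions is checked in Section~\ref{s.closed}. The second one shows that $R$ is smooth.

\begin{theorem}\label{t.cov}
For all $\theta,\theta'\in\R$ and all integers $j,l\geq0$,
\[
\EE\big[F_t^{(j)}(\theta)F_t^{(l)}(\theta')\big]=(-1)^lR^{(j+l)}(\theta-\theta')\,t+O(\sqrt t)\qquad\text{as }t\to\infty.
\]
Moreover, $F_t/\sqrt t$ converges in law in $C^\infty(\R)$ to the centered stationary Gaussian process $\mathcal H$ with covariance function $R$.
\end{theorem}

\begin{corollary}\label{c.cum}
Let $\kappa_j(t)$ be the $j$-th cumulant of the density $\rho(t,\cdot)$. As $t\to\infty$, the variables $(\kappa_j(t)-t1_{j=2})/\sqrt t$, $j\geq1$, converge jointly in law, and with their second moments, to the Gaussian variables $\mathcal H^{(j)}(0)$. The limiting variances are
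\begin{equation}\label{e.cumvar}
(-1)^jR^{(2j)}(0)=(2j)!\sum_{k\in2\pi\Z\setminus\{0\}}\int_0^\infty\frac{k^{2j}\,w\,e^{-w/\beta^2}}{(w+k^2)^{2j+1}}\,dw.
\end{equation}
In addition, the law of $(x-X_t)/\sqrt t$ under $\rho(t,x)dx$ converges weakly to $\cN(0,1)$, in probability.
\end{corollary}

Our last theorem says how long it takes for these diffusivities to become visible. Let $d_2$ be the quadratic Wasserstein distance, and set $D=\sigma^2(\beta)-1$ and $\Sigma^2=\Sigma^2(\beta)$.

\begin{theorem}\label{t.unif}
There is a universal constant $C$ such that, for all $\beta>0$ and $t>0$,
\begin{align*}
\big|\|X_t\|_2-\sqrt{Dt}\big|&\leq4, & d_2\big(X_t,\cN(0,Dt)\big)&\leq4+C(Dt)^{3/8},\\
\big|\|F_t(0)\|_2-\sqrt{\Sigma^2t}\big|&\leq C\beta, & d_2\big(F_t(0),\cN(0,\Sigma^2t)\big)&\leq C\beta+C\beta^{1/4}(\Sigma^2t)^{3/8}.
\end{align*}
\end{theorem}

\begin{corollary}\label{c.torus}
Take $\beta=1$ and a white noise of spatial period $L$. Suppose that $L\to\infty$ and $t/L^{3/2}\to\infty$. Then the annealed endpoint law, rescaled by $t^{1/2}L^{1/4}$, converges to $\cN(0,\sqrt\pi/8)$, and
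\[
\frac{\log\bar Z_t+(\frac1{24}+\frac1{2L})t}{t^{1/2}L^{-1/4}}\Rightarrow\cN(0,\sqrt\pi/4).
\]
In both cases the second moments converge as well.
\end{corollary}

\subsection{Motivation}
The formulas of Theorem~\ref{t.main} were predicted by the replica method. Brunet and Derrida \cite{BD00,BD00b} obtained \eqref{e.Sigma} by continuing the Bethe ansatz to a non-integer number of particles. Brunet \cite[Eqs.~(20), (21)]{Bru03} obtained \eqref{e.sigma} and \eqref{e.brunet} from a twisted version of the same calculation, and asked for a more direct explanation of \eqref{e.brunet}. A proof of this relation was the stated aim of \cite{GK23}, where it was checked to low order in $\beta$ and left open.

Three further questions are raised in \cite[Sections 1.2 and 1.4]{GK23}: whether $\sigma^2(\beta)\asymp\beta$ for large $\beta$, whether the endpoint remains Gaussian on a growing torus with $L\ll t^{2/3}$, and whether the thermal fluctuations satisfy a quenched central limit theorem. They are answered by \eqref{e.large}, Corollary~\ref{c.torus} and Corollary~\ref{c.cum}, respectively. For the free energy, the order $tL^{-1/2}$ of the variance was proved in \cite{DGK23}, starting from equilibrium. Corollary~\ref{c.torus} supplies the constant and the limit law for the point-to-line polymer.

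The process $\theta\mapsto F_t(\theta)$ was studied by Corwin, Gu and Sorensen \cite{CGS24}. They proved that it has a Gaussian limit, with a covariance given by a Brownian bridge expectation. They also conjectured that the fluctuations of the quenched cumulants are obtained by differentiating this limit \cite[Conjecture 2.7]{CGS24}. What is new in Theorem~\ref{t.cov} is the evaluation \eqref{e.R} and the convergence of all derivatives, which settles the conjecture. To our knowledge, \eqref{e.R} had not been predicted for $\theta\neq0$.

\subsection{Context}
We refer to \cite{GK24} for a survey of the periodic KPZ equation. For the exclusion process on a ring, the diffusion constant of the current was computed by Derrida and Mallick \cite{DM97}; their formula is a discrete counterpart of \eqref{e.Sigma}. The replica calculation was recently extended to two non-crossing polymers in \cite{DLD26}. Gaussian fluctuations in thin cylinders were proved for first passage percolation in \cite{CD13}.

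For $t\asymp L^{3/2}$ one expects the non-Gaussian limits associated with the periodic KPZ fixed point and the periodic directed landscape \cite{BL18,BLL26,ACS26}. The range of Corollary~\ref{c.torus} should therefore be optimal, but we do not prove this. We also do not treat colored noise, or the disorder cumulants of order three and higher.

Our proof relies on three earlier ingredients. The first is the martingale decomposition of the height with an explicit corrector, from \cite{DGK23,GK24}. The second is the jointly invariant measure for two slopes, constructed in \cite{CGS24} through the periodic Pitman transform. The third is a formula of Matsumoto and Yor \cite{MY05} for the exponential functional of one Brownian bridge.

\subsection{Sketch of the argument and main challenges}
This subsection is informal. The Clark--Ocone formula, used in \cite{DGK23,GK23}, leads to squares of conditional expectations, which are hard to evaluate. We use instead a formula of Green--Kubo type (see \cite{KLO12}), in which the corrector appears linearly and is paired with the growth rate of the height $h$.

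Up to a constant and the zero mode of the noise, the spatial average of $h$ grows at the rate $\frac12\int(\nabla h)^2$. The invariant measure has the formal density $\exp(-\frac1{2v}\int(\nabla h)^2)$, with $v=\beta^2$. Pairing an observable with the growth rate therefore amounts to differentiating its mean in $v$. This is the source of the derivative in \eqref{e.brunet}. Since $\int(\nabla h)^2$ is infinite, we give the statement a meaning through a short time expansion.

For two slopes, the stationary profiles are built from two Brownian bridges, and only the variance of the first one is differentiated. The key step is to write this partial derivative as the difference of two derivatives that can be computed from the invariance of the Pitman transform. The corrector cancels in the difference, and what remains is
\[
R(\theta)=v+v^2\frac{d}{dv}\E\log\int_0^1e^{\sqrt{2v}\,b(y)+\theta y}dy,\qquad v=\beta^2,
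\]
with $b$ a single standard Brownian bridge.

Theorem~\ref{t.unif} needs a separate idea, because the available mixing estimates are not uniform in $\beta$. We replace them by total positivity, which shows that the past changes an increment of the winding martingale by a bounded amount, whatever the value of $\beta$.

\subsection{Organization of the paper}
Section~\ref{s.mart} approximates $F_t$, with all its derivatives, by a martingale. Section~\ref{s.short} contains the short time expansion. In Section~\ref{s.var} we compute the covariance of the martingale and prove Theorems~\ref{t.main} and \ref{t.cov} and Corollary~\ref{c.cum}. Section~\ref{s.torus} proves Theorem~\ref{t.unif} and Corollary~\ref{c.torus}. The results that we quote are stated in Appendix~\ref{s.app}.

\subsection{Notations}
(i) $q_t$ and $G_t$ are the heat kernels of $\frac12\Delta$ on $\R$ and on $\bT$. For $f\in C(\bT)$ we write $\bar f=\int_\bT f$.

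(ii) $W,W_1,W_2$ are independent Brownian bridges on $\bT$ with their spatial averages subtracted. Thus $W$ is a stationary Gaussian field with covariance $K(x-y)$, where $K(z)=\frac1{12}-\frac12z(1-z)$ on $[0,1]$, and $W-W(0)$ is a standard bridge.

(iii) $\EE$ and $\E_W$ average over $\xi$ and $W$, respectively. $\E$ and $\|\cdot\|_p$ refer to all the randomness. $\F_t$ is generated by the noise on $(-\infty,t]\times\bT$, and $B_t=\int_0^t\int_\bT\xi$ is its zero mode.

(iv) The exponent $p\in[1,\infty)$ is arbitrary. Outside Theorem~\ref{t.unif} and Section~\ref{s.torus}, constants may depend on $\beta$, on $p$ and on the order of a derivative.

\section{Tilted free energy and martingale approximation}\label{s.mart}

In this section we show that $F_t$ stays within a bounded distance of a martingale with stationary increments, and that the same is true for each derivative in $\theta$. The main result is Proposition~\ref{p.mart}.

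\subsection{The tilted propagator}
Let $\cZ_{t,s}(x,y)$, $s<t$, be the positive, jointly continuous propagator of \eqref{e.she}. Then $Z(t,x)=\cZ_{t,0}(x,0)$ and $\cZ_{t,s}(x+1,y+1)=\cZ_{t,s}(x,y)$. Define
\[
\G^\theta_{t,s}(x,y)=e^{-\theta^2(t-s)/2}\sum_{n\in\Z}e^{\theta(x+n-y)}\cZ_{t,s}(x+n,y),\qquad \G_{t,s}=\G^0_{t,s}.
\]
These kernels are periodic in $x$ and in $y$. As integral operators on $\bT$ they satisfy $\G^\theta_{t,s}\G^\theta_{s,r}=\G^\theta_{t,r}$, and
\[
F_t(\theta)=\log\int_\bT\G^\theta_{t,0}(x,0)dx+\gamma t.
\]
Besides translation invariance, we use the time reversal and shear symmetries of the noise. For fixed $s<t$ and fixed $\eta\in\R$, respectively, they give
\begin{align}
\{\G^\theta_{t,s}(y,x)\}_{\theta,x,y}&\law\{\G^{-\theta}_{t,s}(x,y)\}_{\theta,x,y},\label{e.rev}\\
\{\G^{\theta+\eta}_{t,s}(x+\eta t,y+\eta s)\}_{\theta,s,t,x,y}&\law\{\G^\theta_{t,s}(x,y)\}_{\theta,s,t,x,y}.\label{e.shear}
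\end{align}
The shear leaves $B$ unchanged, so \eqref{e.shear} holds jointly with $B$. It also shows that $F_t$ is stationary in $\theta$.

\subsection{Endpoint densities and smoothness in the slope}
Let $\mu^\theta_{t,s}$ and $\hat\mu^\theta_{t,s}$ be the probability densities on $\bT$ with
\[
\mu^\theta_{t,s}(x)\propto\int_\bT\G^\theta_{t,s}(x,y)dy,\qquad
\hat\mu^\theta_{t,s}(y)\propto\int_\bT\G^\theta_{t,s}(x,y)dx.
\]
By Proposition~\ref{p.mix} and \eqref{e.shear}, for $r\leq s\leq t-1$ and all $\theta$,
\begin{equation}\label{e.mix}
\Big\|\sup_x\mu^\theta_{t,s}(x)^{\pm1}\Big\|_p\leq C,\qquad
\Big\|\sup_x\big|\log\mu^\theta_{t,s}(x)-\log\mu^\theta_{t,r}(x)\big|\Big\|_p\leq Ce^{-\lambda(t-s)}.
\end{equation}
Hence $\mu^\theta_t=\lim_{s\to-\infty}\mu^\theta_{t,s}$ exists. It is $\F_t$-measurable and stationary in $t$, and $\mu^\theta_t\propto\G^\theta_{t,s}\mu^\theta_s$.

We will use two elementary facts. The first is the Landau--Kolmogorov inequality for a smooth map $g:\R\to L^p$:
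\begin{equation}\label{e.LK}
\sup_\theta\|g^{(j)}(\theta)\|_p\leq C\sup_\theta\|g(\theta)\|_p^{\frac1{j+1}}\,\sup_\theta\|g^{(j+1)}(\theta)\|_p^{\frac j{j+1}}.
\end{equation}
For the second, let $g_\theta(x)$ be a random function that is smooth in $\theta$, and let $\nu_\theta$ be the probability density on $\bT$ proportional to $e^{g_\theta}$. For $j\geq1$, the derivative $\partial_\theta^j\log\int_\bT e^{g_\theta}$ is a linear combination of products of terms $\int_\bT\nu_\theta\prod_l\partial_\theta^{i_l}g_\theta$. In each product the orders $i_l\geq1$ add up to $j$. Suppose that $\sup_x\nu_\theta(x)$ is bounded in every $L^p$, and that $\sup_x\|\partial_\theta^ig_\theta(x)\|_p\leq C_{i,p}A^i$ for all $i\geq1$ and all $p$. Then H\"older's inequality gives
\begin{equation}\label{e.faa}
\Big\|\partial_\theta^j\log\int_\bT e^{g_\theta}\Big\|_p\leq CA^j.
\end{equation}

\begin{lemma}\label{l.smooth}
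For each $j\geq0$, the norms $\|\partial_\theta^j\log\mu^\theta_{t,s}(x)\|_p$ and $\|\partial_\theta^j\log\hat\mu^\theta_{t,s}(x)\|_p$ are bounded uniformly in $\theta\in\R$, $x\in\bT$ and $t-s\geq1$.
\end{lemma}

\begin{proof}
By \eqref{e.rev} and \eqref{e.mix}, it suffices to consider $\mu$ and $j\geq1$.

\emph{Step 1, a polynomial bound.} For $0<t-s\leq1$, Proposition~\ref{p.mom} and Jensen's inequality show that $\int_\bT\G_{t,s}(x,y)dx$ has bounded positive and negative moments. The ratio $\bar Z_t/\bar Z_s$ is an average of this quantity against an independent probability measure in $y$, so it has the same property. Therefore $\|F_t(\theta)\|_p=\|F_t(0)\|_p\leq Ct$ for $t\geq1$.

The function $u\mapsto\log^k(e^k+u)$ is concave on $[0,\infty)$, so
\[
\int_\R|x|^k\rho(t,x)dx\leq\log^k\Big(e^k+e^{t/2-F_t(0)}\big(e^{F_t(1)}+e^{F_t(-1)}\big)\Big).
\]
The right side has $L^p$ norm at most $Ct^k$. Expressing cumulants through moments and using stationarity in $\theta$, we get
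\begin{equation}\label{e.poly}
\|F_t^{(j)}(\theta)\|_p\leq Ct^j,\qquad t\geq1.
\end{equation}
By \eqref{e.rev}, the process $\theta\mapsto\log\int_\bT\G^\theta_{t,s}(x,y)dy$ has the law of $F_{t-s}(-\theta)$ up to a constant. Applying \eqref{e.faa} to the normalization of $\mu^\theta_{t,s}$ then gives
\begin{equation}\label{e.poly2}
\|\partial_\theta^j\log\mu^\theta_{t,s}(x)\|_p\leq C(t-s)^j.
\end{equation}

\emph{Step 2, interpolation.} Let $s-1\leq r\leq s\leq t-1$, and put $g(\theta)=\log\mu^\theta_{t,s}(x)-\log\mu^\theta_{t,r}(x)$. By \eqref{e.mix}, \eqref{e.poly2} and \eqref{e.LK},
\[
\|g^{(j)}(\theta)\|_p\leq C(t-s)^je^{-\lambda(t-s)/(j+1)}.
\]
These bounds are summable over $s=t-1,t-2,\dots$, and the lemma follows by telescoping.
\end{proof}

\subsection{The martingale}
Following \cite{DGK23,GK24}, we define for $f\in C(\bT)$
\[
\chi(f)=\E_W\log\int_\bT e^{f+\beta W},\qquad \chi_0(f)=\chi(f)-\bar f.
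\]
The functional $\chi$ is monotone and invariant under rotations of $\bT$, and $\chi(f+a)=\chi(f)+a$ for constants $a$. In particular, it is $1$-Lipschitz in the uniform norm, and $\chi_0$ is unchanged when a constant is added to $f$.

The invariance of the Brownian bridge (Proposition~\ref{p.cgs}), together with \eqref{e.rev} and \eqref{e.shear}, gives
\begin{equation}\label{e.back}
\int_\bT e^{\beta W(x)}\G^\theta_{t,s}(x,y)dx=e^{a+\beta W'(y)},\qquad W'\law W,\qquad \E a=-\gamma(t-s).
\end{equation}
Here $a$ is the spatial average of the logarithm of the left side. Its mean is additive in $t-s$ and stays within a bounded distance of $\EE\log\bar Z_{t-s}$, which identifies the constant $\gamma$. Multiplying \eqref{e.back} by $e^{f(y)}$, integrating and taking logarithms, we obtain
\begin{equation}\label{e.harm}
\EE\,\chi\big(\log\G^\theta_{t,s}e^f\big)=\chi(f)-\gamma(t-s).
\end{equation}

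Define
\[
M_t(\theta)=\chi\big(\log\G^\theta_{t,0}\mu^\theta_0\big)-\chi\big(\log\mu^\theta_0\big)+\gamma t,\qquad M_0(\theta)=0.
\]
Since $\mu^\theta_s\propto\G^\theta_{s,0}\mu^\theta_0$, for $0\leq s<t$ we have
\begin{equation}\label{e.incr}
M_t(\theta)-M_s(\theta)=\chi\big(\log\G^\theta_{t,s}\mu^\theta_s\big)-\chi\big(\log\mu^\theta_s\big)+\gamma(t-s).
\end{equation}
By \eqref{e.harm}, $M_t(\theta)$ is an $\F_t$-martingale. Its increments are time shifts of a functional of the white noise, so they are stationary and ergodic.

\begin{proposition}\label{p.mart}
For each $t$, the map $\theta\mapsto M_t(\theta)\in L^p$ is smooth. Each derivative $M_t^{(j)}(\theta)$ is a martingale with stationary ergodic increments, and
\begin{equation}\label{e.approx}
\sup_{t\geq1,\ \theta\in\R}\big\|F_t^{(j)}(\theta)-M_t^{(j)}(\theta)\big\|_p<\infty,\qquad j\geq0.
\end{equation}
There is a smooth function $\cR$ such that $\EE[M_t(\theta)M_t(\theta')]=t\,\cR(\theta-\theta')$.
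\end{proposition}

\begin{proof}
For $t\geq1$ and $n\geq1$, let
\[
r_n(\theta)=\chi(\log\mu^\theta_{t,-n})-\chi(\log\mu^\theta_{0,-n})+\log\int_\bT\hat\mu^\theta_{t,0}\,\mu^\theta_{0,-n}-\log\hat\mu^\theta_{t,0}(0).
\]
The last two terms add up to $\log\int_\bT\G^\theta_{t,0}\mu^\theta_{0,-n}+\gamma t-F_t(\theta)$. By \eqref{e.mix}, $r_n$ therefore converges to $M_t-F_t$ in $L^p$, uniformly in $\theta$.

By Lemma~\ref{l.smooth} and \eqref{e.faa} with $A=1$, every derivative of $r_n$ is bounded in $L^p$, uniformly in $n,t,\theta$. Applying \eqref{e.LK} to $r_n-r_{n'}$ shows that all the derivatives converge. This proves \eqref{e.approx} and, with \eqref{e.poly}, the smoothness of $M_t$ for $t\geq1$. For $t<1$, write $M_t=M_{t+1}-(M_{t+1}-M_t)$ and note that the bracket is a time shift of $M_1$.

The derivatives are $L^p$ limits of difference quotients, so they inherit the martingale property and the stationary ergodic increments. Finally, $\EE[M_t(\theta)M_t(\theta')]$ is additive and locally bounded in $t$, hence linear. By \eqref{e.shear} and the rotation invariance of $\chi$, it depends on the slopes only through $\theta-\theta'$.
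\end{proof}

\section{Short time behavior of the mean height}\label{s.short}

We now prove two estimates, valid as $t\to0$, on the growth of the spatial average of the height. For $f\in C(\bT)$, let
\[
H_t(f)=\int_\bT\log(\G_{t,0}e^f)(x)dx-\bar f+\gamma t,\qquad \Lambda_t(f)=\EE H_t(f).
\]
Neither quantity changes when a constant is added to $f$. In the rest of the section, $t\leq1$, $f=\beta W$ is independent of $\xi$, and $V_s=\G_{s,0}e^f$. By \eqref{e.back} and \eqref{e.rev}, $\E H_t(f)=0$.

\subsection{The polymer at short times}
We have $\|e^{f(y)-f(x)}-1\|_p\leq C\min(1,|x-y|^{1/2})$. Together with Proposition~\ref{p.mom}, this gives $\|V_s(x)e^{-f(x)}-1\|_p\leq Cs^{1/4}$ for $s\leq1$. Moreover, $V_s(x)\geq e^{\min f}\int_\bT\G_{s,0}(x,y)dy$ has bounded negative moments. Hence
\begin{equation}\label{e.V}
\big\|\big(V_s(x)e^{-f(x)}\big)^{\pm1}-1\big\|_p\leq Cs^{1/4}.
\end{equation}
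Let $P_x$ be the probability measure on $\R$ with density $q_1(z)\omega_x(z)$, where
\[
\omega_x(z)=\frac{\cZ_{t,0}(x,x+\sqrt tz)}{q_t(\sqrt tz)}\,\frac{e^{f(x+\sqrt tz)}}{V_t(x)}.
\]
It describes the rescaled displacement of the polymer that runs backward from $(t,x)$. The law of $\omega_x$ does not depend on $x$. By \eqref{e.V} and Proposition~\ref{p.mom},
\begin{equation}\label{e.omega}
\|\omega_x(z)-1\|_p\leq Ct^{1/4}(1+|z|).
\end{equation}
For $\phi\in C(\bT)$, write $\phi^x(z)=\phi(x+\sqrt tz)-\phi(x)$. The first two derivatives of $H_t$ with respect to the initial data are
\begin{equation}\label{e.Hder}
\begin{aligned}
H_t'(f)[\phi]&=\int_\bT\int_\R\phi^x(z)q_1(z)\big(\omega_x(z)-1\big)dzdx,\\
H_t''(f)[\phi,\psi]&=\int_\bT\operatorname{Cov}_{P_x}(\phi^x,\psi^x)dx.
\end{aligned}
\end{equation}
In the first line we subtracted $1$ from $\omega_x$, which is allowed because $\int_\bT\phi^x(z)dx=0$. The same identity gives $\E H_t'(f)[\phi]=0$.

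\begin{lemma}\label{l.N}
We have $\|H_t(f)-\beta B_t\|_2\leq Ct^{3/4}$.
\end{lemma}

\begin{proof}
The variable is centered, and we apply the Gaussian Poincar\'e inequality to it as a function of $(\xi,W)$. The Malliavin derivative of $V_t(x)$ with respect to the noise at $(s,y)$ is $\beta\G_{t,s}(x,y)V_s(y)$; see \cite[Section 2]{DGK23}. The derivative of $H_t(f)-\beta B_t$ is therefore
\[
\beta\int_\R q_{t-s}(x-y)\Big(\frac{\cZ_{t,s}(x,y)}{q_{t-s}(x-y)}\frac{V_s(y)}{V_t(x)}-1\Big)dx.
\]
By \eqref{e.V} and Proposition~\ref{p.mom}, the bracket has $L^2$ norm at most $C(t^{1/4}+|x-y|^{1/2})$. The noise thus contributes at most $Ct\cdot t^{1/2}$ to the variance.

The Cameron--Martin norm of $W$ is $\|\phi'\|_{L^2(\bT)}$. If this norm is at most $1$, then $\int_\bT\phi^x(z)^2dx\leq tz^2$, and \eqref{e.Hder} gives
\[
|H_t'(f)[\phi]|\leq\sqrt t\int_\R|z|q_1(z)\Big(\int_\bT|\omega_x(z)-1|^2dx\Big)^{1/2}dz.
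\]
The right side does not depend on $\phi$. By \eqref{e.omega}, its second moment is at most $Ct^{3/2}$, which bounds the contribution of $W$.
\end{proof}

\subsection{The growth rate as a derivative in the variance}
Call a functional $\Psi:C(\bT)\to\R$ \emph{regular} if it is of class $C^2$ and its first two derivatives are given by signed measures $\Psi'(f;dy)$ and $\Psi''(f;dy_1,dy_2)$ whose total variations are bounded uniformly in $f$.

\begin{proposition}\label{p.key}
For every regular $\Psi$,
\[
\lim_{t\to0}\frac1t\,\E\big[\Psi(\beta W)\Lambda_t(\beta W)\big]=\beta^4\frac{d}{dv}\E\Psi(\sqrt vW)\Big|_{v=\beta^2}.
\]
\end{proposition}

\begin{proof}
Let $\tilde f$ be an independent copy of $f=\beta W$. For $r\in[0,1]$, put $f_r=rf+\sqrt{1-r^2}\tilde f$ and $J(r)=\E[\Psi(f_r)H_t(f)]$. We need the limit of $J(1)/t$.

Write $K_y=K(\cdot-y)$. Gaussian integration by parts gives
\begin{align*}
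J'(r)&=\beta^2\,\E\int_\bT H_t'(f)[K_y]\,\Psi'(f_r;dy),\\
J''(r)&=\beta^4\,\E\int_{\bT^2}H_t''(f)[K_{y_1},K_{y_2}]\,\Psi''(f_r;dy_1,dy_2).
\end{align*}
Since $f_0$ is independent of $(f,\xi)$, and $H_t(f)$ and $H_t'(f)$ are centered, we have $J(0)=J'(0)=0$. Thus $J(1)=\int_0^1(1-r)J''(r)dr$.

We claim that, as $t\to0$,
\begin{equation}\label{e.claim}
\E\sup_{y_1,y_2}\big|t^{-1}H_t''(f)[K_{y_1},K_{y_2}]-K(y_1-y_2)\big|\to0.
\end{equation}
The function $K$ is Lipschitz, so $|t^{-1/2}K_y^x(z)|\leq|z|$. Replacing $P_x$ by the standard Gaussian law therefore changes $t^{-1}\operatorname{Cov}_{P_x}(K^x_{y_1},K^x_{y_2})$ by at most $C(\epsilon_x+\epsilon_x^2)$, where
\[
\epsilon_x=\int_\R(1+z^2)q_1(z)|\omega_x(z)-1|dz.
\]
This bound does not involve $y_1,y_2$, and $\|\epsilon_x\|_2\leq Ct^{1/4}$ by \eqref{e.omega}. Next, by dominated convergence,
\[
\int_\bT\int_\R q_1(z)\big|t^{-1/2}K^x_y(z)-zK'(x-y)\big|^2dzdx\to0,
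\]
and the left side does not depend on $y$. Finally, $\int_\bT K'(x-y_1)K'(x-y_2)dx=K(y_1-y_2)$, because the Fourier coefficient of $K$ at $k\in2\pi\Z\setminus\{0\}$ is $k^{-2}$ and $\bar K=0$. This proves \eqref{e.claim}.

Since $f_r\law f$ and $\Psi''$ has bounded total variation, we conclude that
\[
\frac{J(1)}t\to\frac{\beta^4}2\,\E\int_{\bT^2}K(y_1-y_2)\Psi''(f;dy_1,dy_2).
\]
By Gaussian integration by parts, this is the right side of the asserted identity.
\end{proof}

\section{A covariance formula}\label{s.var}

Here we identify the function $\cR$ of Proposition~\ref{p.mart} with the function $R$ in \eqref{e.R}. We first express $\cR$ through two Brownian bridges and the corrector, then eliminate the corrector, and finally evaluate the remaining expectation.

\subsection{Reduction to the jointly invariant measure}
For $f,g\in C(\bT)$, define the periodic Pitman transform
\[
T_\theta(f,g)(x)=f(x)+\log\int_0^1e^{(g-f)(x+y)-\theta y}dy.
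\]
We have $\mu^\theta_{0,-n}(x)\propto e^{\theta x}\int_\R\cZ_{0,-n}(x,y)e^{-\theta y}dy$. Proposition~\ref{p.cgs} with slopes $0$ and $-\theta$ therefore gives, modulo additive constants in each function,
\begin{align}
(\log\mu^0_0,\log\mu^\theta_0)&\law\big(\beta W_1,T_\theta(\beta W_1,\beta W_2)\big),\label{e.joint}\\
T_\theta(\sqrt vW_1,\sqrt vW_2)&\law\sqrt vW\qquad\text{for every }v>0.\label{e.burke}
\end{align}
Keeping the parameter $\beta$ in $\chi_0$ fixed, define
\[
\Phi_\theta(v_1,v_2)=\E\,\chi_0\big(T_\theta(\sqrt{v_1}W_1,\sqrt{v_2}W_2)\big),\qquad v_1,v_2>0.
\]
Explicitly,
\begin{align*}
\chi_0(T_\theta(f,g))={}&\E_W\log\int_\bT\int_0^1e^{\beta W(x)+f(x)+(g-f)(x+y)-\theta y}dydx\\
&-\bar f-\int_\bT\log\Big(\int_0^1e^{(g-f)(x+y)-\theta y}dy\Big)dx.
\end{align*}
The first two derivatives of this expression in $(f,g)$ are averages of means and covariances of point evaluations. It follows that $\Phi_\theta$ is $C^1$, and that $\Psi_\theta(f)=\E_{W_2}\chi_0(T_\theta(f,\beta W_2))$ is regular.

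\begin{lemma}\label{l.GK}
We have $\cR(\theta)=\beta^2+\beta^4\big[\partial_1\Phi_\theta(\beta^2,\beta^2)+\partial_1\Phi_{-\theta}(\beta^2,\beta^2)\big]$.
\end{lemma}

\begin{proof}
Let $c^\theta_t=\chi_0(\log\mu^\theta_t)$. From the definition of $M$,
\begin{equation}\label{e.dec}
M_t(\theta)-\beta B_t=(c^\theta_t-c^\theta_0)+N^\theta_t,\qquad N^\theta_t=H^\theta_t(\log\mu^\theta_0)-\beta B_t,
\end{equation}
where $H_t^\theta$ is defined as $H_t$ with $\G^\theta$ in place of $\G$. By \eqref{e.shear}, $(H^\theta_t(f),B_t)\law(H_t(f),B_t)$ for each $f$. Also, $\log\mu_0^\theta$ has the law of $\beta W$ modulo constants and is independent of the noise after time $0$. Lemma~\ref{l.N} and the martingale property thus give
\begin{equation}\label{e.two}
\|N^\theta_t\|_2\leq Ct^{3/4},\qquad \EE[c^\theta_0-c^\theta_t\,|\,\F_0]=\EE[N^\theta_t\,|\,\F_0]=\Lambda_t(\log\mu^\theta_0).
\end{equation}

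The zero mode of the noise enters $\cZ_{t,s}$ only through the scalar factor $e^{\beta(B_t-B_s)}$. Hence the left side of \eqref{e.dec} is independent of $B$, and its $L^2$ norm is at most $\sqrt{t\cR(0)}$. As $t\to0$, we obtain
\[
t\cR(\theta)=\beta^2t+\EE\big[(c^\theta_t-c^\theta_0)(c^0_t-c^0_0)\big]+O(t^{5/4}).
\]
By stationarity, $\EE[c^\theta_tc^0_t]=\EE[c^\theta_0c^0_0]$. Together with \eqref{e.two}, this gives
\begin{align*}
\EE\big[(c^\theta_t-c^\theta_0)(c^0_t-c^0_0)\big]&=\EE\big[c^\theta_0(c^0_0-c^0_t)\big]+\EE\big[c^0_0(c^\theta_0-c^\theta_t)\big]\\
&=\EE\big[c^\theta_0\Lambda_t(\log\mu^0_0)\big]+\EE\big[c^0_0\Lambda_t(\log\mu^\theta_0)\big].
\end{align*}
By \eqref{e.joint}, the first term equals $\E[\Psi_\theta(\beta W)\Lambda_t(\beta W)]$. By \eqref{e.shear}, $(\mu^\theta_0,\mu^0_0)\law(\mu^0_0,\mu^{-\theta}_0)$, so the second term is the same expression with $-\theta$ in place of $\theta$. We divide by $t$ and apply Proposition~\ref{p.key}.
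\end{proof}

\subsection{Elimination of the corrector}
Define
\[
\ell_\theta(v)=\E\log\int_0^1e^{\sqrt v(W(y)-W(0))-\theta y}dy.
\]

\begin{lemma}\label{l.cancel}
We have $\partial_1\Phi_\theta(\beta^2,\beta^2)=\ell_\theta'(2\beta^2)$.
\end{lemma}

\begin{proof}
We compute $\Phi_\theta$ along two lines through $(\beta^2,\beta^2)$. Put $\varphi(v)=\E\chi_0(\sqrt vW)$. On the diagonal, \eqref{e.burke} gives
\begin{equation}\label{e.diag}
\Phi_\theta(v,v)=\varphi(v).
\end{equation}

Next, let $f=\beta W_1$ and fix $g\in C(\bT)$. By Fubini's theorem,
\[
\int_\bT e^{T_\theta(f,g)+\beta W}=\int_\bT e^{g+S},\qquad S(z)=-f(z)+\log\int_0^1e^{(\beta W+f)(z-y)-\theta y}dy.
\]
With the notation $\check f(x)=f(-x)$, we have $\check S=T_\theta(-\check f,\beta\check W)$. The fields $-\check W_1$ and $\check W$ are independent copies of $W$, so \eqref{e.burke} shows that $S-\bar S\law\beta W$. Taking logarithms and averaging over $W_1$ and $W$, we find
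\[
\E_{W_1}\chi\big(T_\theta(\beta W_1,g)\big)=\chi(g)+\E\bar S,
\]
where the constant $\E\bar S$ does not depend on $g$.

To pass from $\chi$ to $\chi_0$, observe that
\[
T_\theta(f,g)(x)-g(x)=\log\int_0^1e^{(g-f)(x+y)-(g-f)(x)-\theta y}dy.
\]
For $g=\sqrt vW_2$, the mean of this quantity is $\ell_\theta(\beta^2+v)$ at every $x$. Therefore
\begin{equation}\label{e.vert}
\Phi_\theta(\beta^2,v)=\varphi(v)+\E\bar S-\ell_\theta(\beta^2+v).
\end{equation}
We differentiate \eqref{e.diag} and \eqref{e.vert} at $v=\beta^2$ and subtract. The terms $\varphi'(\beta^2)$ cancel, and the lemma follows.
\end{proof}

\subsection{The closed form}\label{s.closed}

\begin{proposition}\label{p.R}
The two expressions in \eqref{e.R} are equal to $\cR(\theta)$.
\end{proposition}

\begin{proof}
Fix $v>0$, and let $I=\int_0^1e^{\sqrt{2v}(W(y)-W(0))-\theta y}dy$. Let $\cE$ be an independent standard exponential variable, and set
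\[
Q(w)=\cosh\sqrt{w+\theta^2/4}-\cosh(\theta/2),\qquad w>0.
\]
Apply Proposition~\ref{p.MY} with $\tau=v/2$ and $x=-\theta/2$. By Brownian scaling, the conditional law of $A_\tau$ is that of $vI/2$. The left side of \eqref{e.MY} is then the probability that $\cE vI/2>u$, and the right side is the probability that $e^{-\theta/2}Q(v\cE)>u$. Hence
\[
\tfrac12v\cE I\law e^{-\theta/2}Q(v\cE).
\]
Taking logarithms and expectations,
\[
\ell_\theta(2v)=\E\log Q(v\cE)-\log v+\text{a constant independent of }v.
\]
Since $0\leq w(\log Q)'(w)\leq C_\theta(1+\sqrt w)$, we may differentiate under the expectation:
\[
2\ell_\theta'(2v)=\E\big[\cE\,(\log Q)'(v\cE)\big]-v^{-1}.
\]
This is even in $\theta$. Lemmas~\ref{l.GK} and \ref{l.cancel} now give
\begin{equation}\label{e.RQ}
\cR(\theta)=\beta^2+2\beta^4\ell_\theta'(2\beta^2)=\int_0^\infty we^{-w/\beta^2}(\log Q)'(w)dw.
\end{equation}

Under the substitution $w=s(s+|\theta|)$ we have $Q(w)=2\sinh\frac s2\sinh\frac{s+|\theta|}2$, and \eqref{e.RQ} becomes the first expression in \eqref{e.R}. For the second, put $a=\sqrt{w+\theta^2/4}$ and use $\frac12\coth\frac z2=\sum_{k\in2\pi\Z}(z+ik)^{-1}$, summed symmetrically:
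\[
(\log Q)'(w)=\frac1{2a}\sum_{k\in2\pi\Z}\Big(\frac1{a+\theta/2+ik}+\frac1{a-\theta/2-ik}\Big)=\sum_{k\in2\pi\Z}\frac1{w+k^2-ik\theta}.
\]
Since $|w+k^2-ik\theta|\geq w+k^2$, the sum can be integrated in $w$, and differentiated in $\theta$, term by term.
\end{proof}

\subsection{Proofs of the limit theorems}

\begin{proof}[Proof of Theorem~\ref{t.cov}]
By Propositions~\ref{p.mart} and \ref{p.R},
\[
\EE\big[M^{(j)}_t(\theta)M^{(l)}_t(\theta')\big]=(-1)^lR^{(j+l)}(\theta-\theta')\,t.
\]
The first assertion follows from \eqref{e.approx}. The central limit theorem for martingales with stationary ergodic increments \cite{Bil61}, applied to linear combinations of the $M_t(\theta)$, gives the convergence of the finite dimensional distributions of $F_t/\sqrt t$. For every $j$ we have $\sup_\theta\|F^{(j)}_t(\theta)\|_2\leq C\sqrt t$, so the Sobolev embedding gives tightness in $C^\infty(\R)$.
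\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.cum}]
We have $\kappa_j(t)-t1_{j=2}=F_t^{(j)}(0)$, so the first assertion is contained in Theorem~\ref{t.cov}. Formula \eqref{e.cumvar} follows by differentiating the series in \eqref{e.R}. For $z\in\R$ and $t\geq1$, Taylor's formula gives
\[
\Big|\log\int_\R e^{z(x-X_t)/\sqrt t}\rho(t,x)dx-\frac{z^2}2\Big|\leq\frac{z^2}{2t}\sup_{|\theta|\leq|z|}|F_t''(\theta)|.
\]
The right side tends to $0$ in probability by Theorem~\ref{t.cov}. This implies the quenched central limit theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Theorem~\ref{t.cov} gives $\Sigma^2(\beta)=R(0)$, and the substitution $s=\beta u$ in \eqref{e.R} yields \eqref{e.Sigma}. By Corollary~\ref{c.cum}, the rescaled annealed endpoint law converges to the convolution of $\cN(0,-R''(0))$ and $\cN(0,1)$. Hence
\begin{equation}\label{e.sR}
\sigma^2(\beta)=1-R''(0).
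\end{equation}

Write $v=\beta^2$, and let the sums below run over $k\in2\pi\Z\setminus\{0\}$. Substituting $w=vu$ in \eqref{e.R} and \eqref{e.cumvar},
\[
\frac{R(0)}{v^2}=\frac1v+\sum_k\int_0^\infty\frac{ue^{-u}}{vu+k^2}du,\qquad
-\frac{R''(0)}{v^2}=\sum_k\int_0^\infty\frac{2k^2ue^{-u}}{(vu+k^2)^3}du.
\]
Integrating the identity
\[
\frac d{du}\frac{u^2e^{-u}}{(vu+k^2)^2}=\frac{2k^2ue^{-u}}{(vu+k^2)^3}-\frac{u^2e^{-u}}{(vu+k^2)^2}
\]
over $(0,\infty)$, we conclude that
\[
-v^2\frac d{dv}\frac{R(0)}{v^2}=1-R''(0).
\]
This is \eqref{e.brunet}. Inserting $R(0)=\int_0^\infty s^2\coth(s/2)e^{-s^2/v}ds$ on the left side gives \eqref{e.sigma}.

For \eqref{e.large}, write $\coth(\beta u/2)=1+2/(e^{\beta u}-1)$ in \eqref{e.sigma} and \eqref{e.Sigma}. The constant $1$ gives the leading terms. The rest follows from $\int_0^\infty u^2(e^{\beta u}-1)^{-1}du=2\zeta(3)\beta^{-3}$ and $\int_0^\infty u^4(e^{\beta u}-1)^{-1}du=O(\beta^{-5})$.
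\end{proof}

\section{Fluctuations on a large torus}\label{s.torus}

All constants in this section are universal. We show that the increments of the martingales $M_t(0)$ and $M_t'(0)$ are close to variables that are independent of the past, and that this property alone gives a quantitative central limit theorem. As martingales in the filtration of a white noise, both processes have continuous versions.

\subsection{Martingales with almost independent increments}

\begin{lemma}\label{l.clt}
Let $m$ be a continuous $\F_t$-martingale with $m_0=0$ and $\EE m_t^2=\alpha t$. Suppose that for all $0\leq s<t$ there are variables $Y_{s,t}$ and $U_{s,t}$, independent of $\F_s$, such that
\[
|m_t-m_s-Y_{s,t}|\leq U_{s,t},\qquad \|U_{s,t}\|_2\leq\delta.
\]
Then $d_2(m_t,\cN(0,\alpha t))\leq C\delta^{1/4}(\alpha t)^{3/8}$ for all $t>0$.
\end{lemma}

\begin{proof}
By scaling, we may take $\delta=1$. We may also assume that $\alpha t\geq1$, since the distance is always at most $2\sqrt{\alpha t}$. Write $A=\langle m\rangle$. By the conditional and the unconditional Minkowski inequalities, both $\EE[A_b-A_a|\F_a]^{1/2}$ and $\sqrt{\alpha(b-a)}$ are within $1$ of $\|Y_{a,b}\|_2$. Thus
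\begin{equation}\label{e.cond}
\Big|\EE[A_b-A_a\,|\,\F_a]^{1/2}-\sqrt{\alpha(b-a)}\Big|\leq2,\qquad 0\leq a<b.
\end{equation}

Divide $[0,t]$ into $n=\lceil\sqrt{\alpha t}\rceil$ equal intervals. Let $[a,b]$ be one of them, and put $v=\alpha t/n\geq\frac12$. By \eqref{e.cond},
\[
\big|\EE[A_b-A_a|\F_a]-v\big|\leq C\sqrt v.
\]
Since $A$ is continuous, $(A_b-A_a)^2$ is the limit of $2\sum_i(A_{s_i}-A_{s_{i-1}})(A_b-A_{s_i})$ along partitions of $[a,b]$ with vanishing mesh. Conditioning on $\F_{s_i}$ and using \eqref{e.cond} and Fatou's lemma, we get
\[
\EE(A_b-A_a)^2\leq2(\sqrt v+2)^2v\leq Cv^2.
\]
The conditionally centered increments of $A$ over the $n$ intervals are orthogonal. Therefore
\[
\|A_t-\alpha t\|_2\leq Cn\sqrt v+C\sqrt n\,v\leq C(\alpha t)^{3/4}.
\]
By the Dambis--Dubins--Schwarz theorem, $m_t=\tilde B(A_t)$, where $\tilde B$ is a Brownian motion and $A_t$ is a stopping time for its filtration. Hence
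\[
\E\big|m_t-\tilde B(\alpha t)\big|^2=\E|A_t-\alpha t|\leq C(\alpha t)^{3/4}.\qedhere
\]
\end{proof}

\subsection{Dependence on the past}
Let
\[
F_{s,t}(\theta)=\log\int_\bT\G^\theta_{t,s}(x,0)dx+\gamma(t-s).
\]
This process is independent of $\F_s$, and $F_{0,t}=F_t$. The first bound below is a deterministic counterpart of the moment estimate in \cite[Corollary 3.9]{GK23}.

\begin{lemma}\label{l.past}
For $0\leq s<t$, almost surely,
\[
\big|M_t'(0)-M_s'(0)-F_{s,t}'(0)\big|\leq4,\qquad \big|M_t(0)-M_s(0)-F_{s,t}(0)\big|\leq U_{s,t},
\]
where $U_{s,t}$ is independent of $\F_s$ and $\|U_{s,t}\|_2\leq C\beta$.
\end{lemma}

\begin{proof}
For $x<x'$ and $y<y'$ we have
\begin{equation}\label{e.TP}
\cZ_{t,s}(x,y)\cZ_{t,s}(x',y')\geq\cZ_{t,s}(x,y')\cZ_{t,s}(x',y).
\end{equation}
For a spatially mollified noise, this is the Karlin--McGregor formula \cite{KM59}. It passes to the limit, and holds at all points simultaneously by continuity.

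Consider the function
\[
w(x,y)=\partial_\theta\log\G^\theta_{t,s}(x,y)+\theta(t-s)=\frac{\sum_n(x+n-y)e^{\theta n}\cZ_{t,s}(x+n,y)}{\sum_ne^{\theta n}\cZ_{t,s}(x+n,y)},
\]
which is periodic in both variables. The quantity $w(x,y)+y$ is a weighted mean of $x+n$. By \eqref{e.TP}, the weights increase with $y$ in the likelihood ratio order, so this mean is nondecreasing in $y$. Since $\cZ_{t,s}(x+n,y)=\cZ_{t,s}(x,y-n)$, the same argument shows that $x-w(x,y)$ is nondecreasing in $x$. By periodicity, $w$ has oscillation at most $1$ in each variable.

Integrating in $\theta$, we find that $\log(\G^\theta_{t,s}/\G_{t,s})$ takes its values in an interval $[a_1,a_1+2|\theta|]$. Applying this on $[r,s]$ and letting $r\to-\infty$, we see that $\log(\mu^\theta_s/\mu^0_s)$ also takes its values in an interval $[a_2,a_2+2|\theta|]$. Recall that $\chi$ is monotone and commutes with adding constants. When the slope changes from $0$ to $\theta$, the three quantities
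\[
\chi(\log\G^\theta_{t,s}\mu^\theta_s),\qquad \chi(\log\mu^\theta_s),\qquad F_{s,t}(\theta)
\]
therefore change by amounts in $[a_1+a_2,a_1+a_2+4|\theta|]$, $[a_2,a_2+2|\theta|]$ and $[a_1,a_1+2|\theta|]$, respectively. By \eqref{e.incr}, $M_t(\theta)-M_s(\theta)-F_{s,t}(\theta)$ changes by at most $4|\theta|$. Dividing by $\theta$ and letting $\theta\to0$ gives the first bound.

For the second, use \eqref{e.back} with $\theta=0$ to write
\[
M_t(0)-M_s(0)=\E_W\Big[a+\gamma(t-s)+\log\int_\bT\mu^0_se^{\beta W'}-\log\int_\bT\mu^0_se^{\beta W}\Big].
\]
Since $\mu^0_s$ is a probability density, the last two terms are bounded by $\beta\|W'\|_\infty$ and $\beta\|W\|_\infty$. Evaluating \eqref{e.back} at $y=0$ gives
\[
|a+\gamma(t-s)-F_{s,t}(0)|\leq\beta\|W\|_\infty+\beta\|W'\|_\infty.
\]
We may thus take $U_{s,t}=2\beta\,\E_W[\|W\|_\infty+\|W'\|_\infty]$. This variable depends only on the noise in $[s,t]$, and $\|U_{s,t}\|_2\leq C\beta$ because $W'\law W$.
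\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.unif}]
By Proposition~\ref{p.R} and \eqref{e.sR}, we have $\EE M_t'(0)^2=Dt$ and $\EE M_t(0)^2=\Sigma^2t$. Lemma~\ref{l.past} with $s=0$ gives
\[
|X_t-M_t'(0)|\leq4,\qquad \|F_t(0)-M_t(0)\|_2\leq C\beta,
\]
which proves the two bounds on the $L^2$ norms. The bounds on $d_2$ follow from Lemma~\ref{l.clt}, applied to $M_t'(0)$ with $\delta=4$ and to $M_t(0)$ with $\delta=C\beta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.torus}]
The solution with period $L$ and unit noise strength has the law of $L^{-1}Z(t/L^2,x/L)$, where $Z$ solves \eqref{e.she} with $\beta=\sqrt L$. Put $\tau=t/L^2$. By \eqref{e.large},
\[
D\tau\sim\frac{\sqrt\pi}8\frac t{L^{3/2}}\to\infty,\qquad \frac{\Sigma^2\tau}{\beta^2}\sim\frac{\sqrt\pi}4\frac t{L^{3/2}}\to\infty.
\]
Theorem~\ref{t.unif} shows that $X_\tau/\sqrt{D\tau}$ and $F_\tau(0)/\sqrt{\Sigma^2\tau}$ converge to $\cN(0,1)$ in $d_2$. Since $\gamma\tau=(\frac1{2L}+\frac1{24})t$, the assertion on the free energy follows.

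For the endpoint, the stationarity of $F_\tau$ in $\theta$ gives $\EE F_\tau''(0)=0$. The mean quenched variance is therefore $\tau$, which is negligible compared with $D\tau$. Hence the annealed endpoint has the same limit as $X_\tau$. It remains to note that $L^2D\tau\sim\frac{\sqrt\pi}8tL^{1/2}$.
\end{proof}

\appendix

\section{Auxiliary results}\label{s.app}

\subsection{Moment bounds and mixing}

\begin{proposition}\label{p.mom}
For $0<t\leq1$ and $x,y\in\R$,
\[
\Big\|\frac{\cZ_{t,0}(x,y)}{q_t(x-y)}-1\Big\|_p\leq Ct^{1/4},\qquad \Big\|\frac{G_t(x-y)}{\G_{t,0}(x,y)}\Big\|_p\leq C.
\]
\end{proposition}

\begin{proof}
The second bound is \cite[Corollary 4.8]{HL22}, in the periodic form stated in the proof of \cite[Lemma 3.6]{GK23}.

For the first, expand $\cZ_{t,0}(x,y)/q_t(x-y)$ in Wiener chaos. Let $Y$ be the difference of two independent Brownian bridges of duration $t$ with the same endpoints. The second moment of the $n$-th term is $\beta^{2n}$ times the integral, over $0=t_0<t_1<\dots<t_n<t$, of the density at the origin of $(Y_{t_1},\dots,Y_{t_n})$ modulo $\Z^n$. A Gaussian density of variance $v\leq1$, wrapped around $\bT$, is bounded by $Cv^{-1/2}$. The joint density is therefore at most
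\[
C^n\Big(\frac t{t-t_n}\Big)^{1/2}\prod_{i=1}^n(t_i-t_{i-1})^{-1/2},
\]
and the second moment is at most $(C\sqrt t)^n/\Gamma(\frac{n+1}2)$. Hypercontractivity and summation over $n\geq1$ complete the proof.
\end{proof}

\begin{proposition}[{\cite{GK21}; see \cite[Proposition A.1]{GK23}}]\label{p.mix}
For a probability measure $\nu$ on $\bT$, let $\rho_\nu(t,\cdot)$ be the probability density on $\bT$ proportional to $\int_\bT\G_{t,0}(\cdot,y)\nu(dy)$. For every $p$ there are $C,\lambda>0$ such that, for $t\geq1$,
\[
\EE\sup_{\nu,x}\rho_\nu(t,x)^{\pm p}\leq C,\qquad \EE\sup_{\nu,\nu',x}|\rho_\nu(t,x)-\rho_{\nu'}(t,x)|^p\leq Ce^{-\lambda t}.
\]
\end{proposition}

\subsection{Invariant measures and exponential functionals}
The first assertion below is classical; see \cite{FQ15}. The second is \cite[Theorems 1.3 and 1.4]{CGS24} for two slopes.

\begin{proposition}\label{p.cgs}
Let $\beta>0$ and $\theta_1,\theta_2\in\R$, and put $b_i(x)=\beta W_i(x)+\theta_ix$. All identities in law are understood modulo an additive constant in each function.

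(i) For every $t>0$, the function $\log\int_\R\cZ_{t,0}(\cdot,y)e^{b_i(y)}dy$ has the law of $b_i$.

(ii) As $n\to\infty$, the pair $\big(\log\int_\R\cZ_{0,-n}(\cdot,y)e^{\theta_iy}dy\big)_{i=1,2}$ converges in law to $(b_1,\tilde b_2)$, where
\[
\tilde b_2(x)=b_1(x)+\log\int_x^{x+1}e^{b_2(y)-b_1(y)}dy.
\]
Moreover, $\tilde b_2$ has the law of $b_2$.
\end{proposition}

\begin{proposition}[{\cite{MY05}}]\label{p.MY}
Let $b$ be a standard Brownian motion and $A_\tau=\int_0^\tau e^{2b_s}ds$. For $\tau,u>0$ and $x\in\R$,
\begin{equation}\label{e.MY}
\E\big[e^{-u/A_\tau}\,\big|\,b_\tau=x\big]=\exp\Big(-\frac{\operatorname{arccosh}^2(ue^{-x}+\cosh x)-x^2}{2\tau}\Big).
\end{equation}
\end{proposition}

\end{document}
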